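# A New Algorithm and Lower Bounds for Streaming Pattern Matching

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper is about the memory needed to find a pattern of length $m$ in a text of length $n$ when each can be read only once. Porat and Porat showed in 2009 that $O(\log m\log n)$ bits suffice, leaving open whether $O(\log n)$ bits, i.e., a constant number of machine words, are enough. We show they are not. When $m\log^4 m\le n\le 2^{\sqrt m}$, any algorithm that reports exactly the occurrences with probability at least $1/2$ uses $\Omega(\sqrt{\log m}\,\log (n/m))$ bits, which is $\Omega(\log^{3/2}n)$ when $n=m^2$. We also consider the case in which each answer separately must be correct with constant probability, for which the known bounds were $\Omega(\log m)$ and $O(\log^2 m)$. For that case we give an algorithm that uses $O(\log m\log\log m)$ bits.

## 1 Introduction

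In streaming pattern matching we read a pattern $p$ of length $m\ge 2$ and then a text $t$ of length $n$. After each character of $t$ we must say whether the text read so far ends with $p$. We cannot go back to either string, so whatever we want to remember about them counts as memory. Deterministic algorithms need $\Omega(m)$ bits, and we therefore consider randomized ones, on inputs fixed independently of their random choices. The strings are binary unless we say otherwise, and all logarithms are to base 2.

Porat and Porat [PP09] showed that $O(\log m\log n)$ bits are enough for all the answers to be correct with high probability. Their algorithm stores $O(\log m)$ Karp–Rabin fingerprints [KR87], a constant number for each prefix of $p$ whose length is a power of 2. Ergün, Jowhari and Sağlam [EJS10] gave a simpler algorithm, and a matching lower bound for a restricted class of filtering algorithms. Breslauer and Galil [BG14] achieved the same memory bound in real time and without ever missing an occurrence. Keeping a sketch for each of logarithmically many prefixes has since become a standard technique (see, e.g., [CKP19]).

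As far as we know, however, the lower bounds for unrestricted algorithms have remained logarithmic. They leave open the possibility that finding a pattern is asymptotically no harder than testing two strings for equality, which takes a single fingerprint. Clifford, Jalsenius, Porat and Sach [CJPS13] studied the weaker requirement that each answer separately be correct with constant probability. They were left with a similar gap, between $\Omega(\log m)$ and $O(\log^2 m)$ bits.

We show that the two requirements have different complexities. In Sections 2 and 3 we give an algorithm that errs at each position with probability at most $\delta$ and uses $O(\log m\,\log((\log m)/\delta))$ bits. For constant $\delta$ this closes the second gap to within a factor of $O(\log\log m)$. In Section 4 we prove our main result, that a constant number of words is not enough when all the answers must be correct. We do not determine the exact complexity in that case. Table 1 shows what is now known.

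**Table 1.** Bits of memory for streaming pattern matching when $n=m^2$.

| | Each answer correct with probability 2/3 | All answers correct with probability 2/3 |
|---|---|---|
| Previous upper bound [PP09] | $O(\log^2 m)$ | $O(\log^2 m)$ |
| Previous lower bound [CJPS13] | $\Omega(\log m)$ | $\Omega(\log m)$ |
| This paper | $O(\log m\log\log m)$ | $\Omega(\log^{3/2} m)$ |

Our lower bounds grow out of an idea that Gagie [Gag09] used for data compression. He treated a one-pass compressor as a finite-state machine and ran it on a periodic string whose repeated substring is incompressible. By a substitution argument, the machine's states are too small to help with any copy of that substring, so it pays for every copy in output bits.

A pattern matcher pays in errors instead, and one fingerprint is enough for it to keep track of one period. We therefore use patterns with many nested periods, each contributing its own incompressible piece; these are instances of Zimin words [Zim84]. A substitution argument shows that any one state can serve only a small fraction of such patterns. A typical pattern is then served by no state at all, and the machine risks an error every time we test it.

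We borrow other ideas as well. Turning a small error probability into a memory bound by testing every possible value of an item is due to Jayram and Woodruff [JW13]. The new difficulty here is that the machine sees the pattern before the text, and so already knows something about the values to be tested. Our algorithm repeatedly cuts strings into blocks and renames the blocks, as in the work of Şahinalp and Vishkin [SV96], Mehlhorn, Sundar and Uhrig [MSU97] and Jeż [Jeż15]. Cutting at the occurrences of a prefix is also the idea behind return words [Dur98].

## 2 Algorithm

We reduce matching $p$ in $t$ to matching a pattern of at most half the length in a shorter text, and recurse. The reduction stores no positions, which would cost up to $\log m$ bits at every level of the recursion. Apart from one counter, it stores only a few short symbols and a hash function of the following kind.

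**Theorem 2.1 (Carter and Wegman, 1979).** *For any integers $\ell\ge\beta\ge1$ there is a family of functions from $\ell$-bit strings to $\beta$-bit strings such that any two distinct strings collide with probability at most $2^{-\beta}$ under a random member. A member can be stored and evaluated in $O(\ell)$ bits.*

Fix $0<\delta\le 1/2$ and let $\beta=\lceil\log((\log m)/\delta)\rceil$. A *symbol* consists of a one-bit *flag* and a $\beta$-bit value. We treat each input bit as a symbol with flag 0. We can encode any string of at most three symbols injectively in $O(\beta)$ bits, so Theorem 2.1 lets us hash such strings to $\beta$ bits using $O(\beta)$ bits of memory.

Call a string *unary* if it does not contain two distinct symbols; the empty string is unary. If $p$ is not unary, then it starts with $a^cb$ for some symbols $a\ne b$ and some $c\ge1$. We call $a^cb$ the *marker*. Two occurrences of the marker cannot overlap, because the $b$ of the earlier one would be an $a$ of the later one.

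We parse a string from left to right into *blocks*. The current block ends as soon as it has three symbols or the string read so far ends with the marker. The zero, one or two symbols left over at the end form the *tail*. A block or tail has flag 1 if the part of the string before it ends with the marker, and flag 0 otherwise. Two blocks, or two tails, *agree* if they have the same contents and the same flag.

When we parse $p$ we discard the blocks that make up its first $c+1$ symbols. Let $C_1,\dots,C_r$ be the remaining blocks, where $r\ge0$. For example, if $p=\mathtt{AABCACBAABC}$, then the marker is $\mathtt{AAB}$ and the remaining blocks are $\mathtt{CAC}$, $\mathtt{BAA}$ and $\mathtt{B}$, with flags 1, 0 and 0. The tail is $\mathtt{C}$, with flag 1.

**Lemma 2.2.** *A string $t$ ends with $p$ if and only if their tails agree and $t$ has at least $r$ blocks, the last $r$ of which agree with $C_1,\dots,C_r$.*

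*Proof.* Suppose $t$ ends with $p$. A block of $t$ ends where the initial marker of this copy of $p$ ends. Since markers cannot overlap, every marker that ends later lies inside the copy. From that point on, therefore, $t$ and $p$ are cut at the same places and given the same flags.

Conversely, suppose the tails and blocks agree. Then $t$ ends with everything that follows the initial marker of $p$. The block $C_1$, or the tail if $r=0$, has flag 1, so this suffix of $t$ is preceded by the marker. ∎

We now choose a random hash function $h$ and replace each block $C$ by the symbol whose flag is that of $C$ and whose value is $h(C)$. Let $p'$ be the string obtained from $C_1,\dots,C_r$, and let $t'$ be the string obtained from all the blocks of $t$.

Recognizing the marker takes a counter of about $\log c$ bits. We leave the flags unhashed so that these counters cannot be large at every level, as the second part of the next lemma will show. We write $\mathrm{occ}(a,p)$ for the number of occurrences of $a$ in $p$.

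**Lemma 2.3.** *We have $|p'|\le|p|/2$ and $|t'|\le |t|/2$. If $p'$ starts with the symbol $a'$, then $\mathrm{occ}(a',p')\le \mathrm{occ}(a,p)/c$.*

*Proof.* Cut the string after each occurrence of the marker. A piece that ends with the marker has length $g\ge2$ and yields $\lceil g/3\rceil\le g/2$ blocks. The final piece, of length $g\ge0$, yields $\lfloor g/3\rfloor$ blocks. This proves the first claim.

The symbol $a'$ has flag 1, so each of its occurrences in $p'$ comes from a block immediately following a marker in $p$. These markers are disjoint and each contains $c$ copies of $a$. ∎

Let $p_0=p$ and let $t_0$ be the text read so far. As long as $p_j$ is not unary, let $a_j^{c_j}b_j$ be its marker and obtain $p_{j+1}$ and $t_{j+1}$ as above, using a new independent hash function $h_j$. We stop at the first unary pattern $p_k=a_k^{c_k}$, where $c_k=0$ if $p_k$ is empty. We report an occurrence if and only if

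1. the tails of $t_j$ and $p_j$ agree for every $j<k$, and
2. $t_k$ ends with $p_k$.

To do this in one pass, each level $j<k$ stores $h_j$, $a_j$, $b_j$, $c_j$, and the tails of $p_j$ and $t_j$ with their flags. It also counts the copies of $a_j$ at the end of $t_j$, up to a maximum of $c_j$. A new symbol completes a marker exactly when it is $b_j$ and the counter stands at $c_j$. Whenever a block ends, the level passes the corresponding symbol to level $j+1$ and starts a new tail. Level $k$ stores only $a_k$, $c_k$ and its counter.

We process the pattern in almost the same way. Level $j$ counts the symbols it receives until one differs from the first, at which point it knows its marker. It then chooses $h_j$, sets its counter to 0, starts an empty tail with flag 1 and continues as it would on a text. When $p$ ends, level $k$ is the first level that has not found a marker. Each lower level saves its tail, and we start on the text with all counters at 0 and all text tails empty with flag 0.

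## 3 Analysis

We first bound the memory and then the probability of error.

**Lemma 3.1.** *We have $k\le\log m$, and the algorithm uses $O(\beta\log m)$ bits of memory whichever hash functions it chooses.*

*Proof.* If $k\ge1$ then $p_{k-1}$ is not unary, so $2\le|p_{k-1}|\le m/2^{k-1}$ by Lemma 2.3. Hence $k\le\log m$.

Let $p_\ell$ be the last non-empty pattern. Applying Lemma 2.3 repeatedly gives
$$c_\ell\le \mathrm{occ}(a_\ell,p_\ell)\le\frac{\mathrm{occ}(a_0,p_0)}{c_0c_1\cdots c_{\ell-1}},$$
so $c_0c_1\cdots c_\ell\le m$. The numbers $c_j$ and the counters thus take
$$O\Big(\sum_{j=0}^{\ell}(1+\log c_j)\Big)=O(\log m)$$
bits in total, even in a self-delimiting encoding. Everything else takes $O(\beta)$ bits per level. The same bounds hold while we read $p$, since no counter at level $j$ ever exceeds the final value of $c_j$. ∎

**Lemma 3.2.** *The algorithm reports every occurrence. At any fixed position where no occurrence ends, it reports one with probability at most $\delta$.*

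*Proof.* If $j<k$ and $t_j$ ends with $p_j$ then, by Lemma 2.2, their tails agree and $t_{j+1}$ ends with $p_{j+1}$. The first claim follows by induction.

For the second claim, let $E_j$ be the event that

- $j<k$ and $t_j$ does not end with $p_j$, but
- their tails agree and $t_{j+1}$ ends with $p_{j+1}$.

If we make a false report, then $t_k$ ends with $p_k$ and $t_0$ does not end with $p_0$, so some $E_j$ occurs.

Fix $h_0,\dots,h_{j-1}$. This determines whether $j<k$ and, if so, it determines $p_j$ and $t_j$ with their blocks, tails and flags. For $E_j$ to be possible, the tails must agree and $t_j$ must have at least $|p_{j+1}|$ blocks, the last $|p_{j+1}|$ of which have the same flags as the retained blocks of $p_j$. Since $t_j$ does not end with $p_j$, Lemma 2.2 shows that two corresponding blocks have different contents.

The first such pair does not depend on $h_j$, and $E_j$ requires it to collide under $h_j$. Hence $\Pr[E_j]\le2^{-\beta}$. By Lemma 3.1 there are at most $\log m$ values of $j$ to consider, so the probability of a false report is at most $2^{-\beta}\log m\le\delta$. ∎

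Lemmas 3.1 and 3.2 together give our upper bound, which does not depend on $n$.

**Theorem 3.3.** *For $0<\delta\le1/2$, we can perform streaming pattern matching in $O(\log m\,\log((\log m)/\delta))$ bits, never missing an occurrence and erring at each position with probability at most $\delta$. In particular, $O(\log m\log\log m)$ bits suffice when $\delta$ is constant.*

By Lemma 2.3 we evaluate at most one hash function per character, amortized. For an alphabet of size $\sigma$ only level 0 needs wider symbols, which adds $O(\log\sigma)$ bits. Taking $\delta=1/n^2$ makes all the answers correct with probability at least $1-1/n$ and recovers Porat and Porat's bound.

## 4 Lower bounds

Theorem 3.3 multiplies $\log(1/\delta)$ by a function of $m$, whereas for testing equality $O(\log m+\log(1/\delta))$ bits are enough. We now show that some such multiplication is unavoidable.

Once we fix its random choices, an algorithm with $S$ bits of memory is a deterministic machine with at most $2^S$ states. We let the state in which it starts the text be an arbitrary function of the pattern. We also let its transitions and answers depend on the position in the text, as well as on the current state and character. Our bounds therefore hold even if preprocessing is unrestricted and neither the random bits nor a position counter count as memory.

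Let $w\ge4$ and $B\ge2$ be integers with $2^{w^2}B\le m$, and let
$$q=2^B,\qquad \varepsilon=\frac1{2w^3q^2}.$$
An *item* is a string of $B$ bits. For a sequence $x=x_1,x_2,\dots$ of items, let $Z_0(x)$ be empty and let
$$Z_j(x)=Z_{j-1}(x)\;x_j\;Z_{j-1}(x).$$
Thus $Z_3(x)=x_1x_2x_1x_3x_1x_2x_1$. The string $Z_j(x)$ has length $(2^j-1)B$, depends only on $x_1,\dots,x_j$, and is both a prefix and a suffix of $Z_i(x)$ for every $i\ge j$.

For a sequence $x$ of $w^2$ items, let the pattern $p(x)$ be $Z_{w^2}(x)$ followed by enough 0s to make its length $m$. Define $R_j(x)$ by
$$p(x)=Z_j(x)\,R_j(x).$$
Since $(2^{w^2}-1)B<m$, the string $R_j(x)$ is never empty.

We divide the indices $1,\dots,w^2$ into $w$ *groups* of $w$ consecutive indices, and write $e(j)$ for the last index in the group containing $j$. A *probe* for $x$ is a string
$$Z_{e(j)}(y)\;R_j(x),$$
where $1\le j\le w^2$ and $y$ is a sequence of $e(j)$ items with $y_i=x_i$ for all $i<j$. In a *random probe* we choose $j$ uniformly, and then $y_j,\dots,y_{e(j)}$ uniformly and independently.

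**Lemma 4.1.** *A probe has length between $m$ and $2m$, and it ends with $p(x)$ if and only if $y_j=x_j$.*

*Proof.* Each of its two parts has length at most $m$. Since $Z_j(y)$ is a suffix of $Z_{e(j)}(y)$, the probe ends with the $m$ characters $Z_j(y)R_j(x)$. Since $Z_{j-1}(y)=Z_{j-1}(x)$, these form $p(x)$ exactly when $y_j=x_j$. ∎

Suppose we put the machine in state $s$ after $i$ characters of the text and give it a random probe for $x$. We say $s$ *handles* $x$ at position $i$ if the answer at the probe's last character is wrong with probability at most $\varepsilon$.

The next lemma is the substitution argument. A state that handles many sequences must know little about one of the $w$ groups. After reading a word built from that group's items, the machine must remember nearly all $w$ of them, because it cannot tell which will be tested. Balancing the number of groups against their size is what produces the square root in our bounds.

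**Lemma 4.2.** *If $S\le wB/2$ then, at any position, each state handles at most $q^{w^2-w}$ sequences.*

*Proof.* Fix a position and a state $s$. Let $G$ be the set of sequences that $s$ handles there, and assume $|G|>q^{w^2-w}$.

Arrange $G$ in a trie of depth $w$ in which each edge is labelled with the $w$ items of one group. If every node had at most $q^{w-1}$ children, there would be at most $q^{w^2-w}$ leaves. Hence there is a sequence $u$, consisting of zero or more whole groups, for which the set
$$V=\{v: v\text{ consists of }w\text{ items and }uv\text{ is a prefix of a member of }G\}$$
has more than $q^{w-1}$ elements. Let $g$ be the number of items in $u$.

For each $d$ with $1\le d\le w$ and each $d$-item prefix $z$ of a member of $V$, choose a sequence $x^z\in G$ that starts with $uz$. If $v$ is any sequence of $w$ items whose first $d-1$ items are those of $z$, then
$$Z_{g+w}(uv)\;R_{g+d}(x^z)\tag{1}$$
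is a probe for $x^z$ with $j=g+d$. We say $z$ *spoils* $v$ if the machine, started in $s$, gives the wrong answer at the end of this probe.

A random probe for $x^z$ has $j=g+d$ with probability $1/w^2$. In that case it has the form (1), with $v$ uniform among $q^{w-d+1}$ possibilities. Because $s$ handles $x^z$, the prefix $z$ spoils at most $w^2\varepsilon q^{w-d+1}$ sequences. There are at most $q^d$ prefixes with $d$ items, so the total number of spoiled sequences is at most
$$\sum_{d=1}^{w}q^d\cdot w^2\varepsilon\, q^{w-d+1}=w^3\varepsilon\, q^{w+1}=\frac{q^{w-1}}2 .$$
The number of unspoiled members of $V$ is therefore greater than
$$q^{w-1}/2\ \ge\ q^{w/2}\ \ge\ 2^S .$$

It follows that there are distinct unspoiled $v,v'\in V$ such that $Z_{g+w}(uv)$ and $Z_{g+w}(uv')$ take the machine from $s$ to the same state. These two strings have the same length, so substituting one for the other changes none of the machine's later answers.

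Let $d$ be the first index at which $v$ and $v'$ differ, and let $z$ consist of the first $d$ items of $v$. Following either string by $R_{g+d}(x^z)$ gives a probe of the form (1). By Lemma 4.1, the probe built from $v$ ends with $p(x^z)$ and the probe built from $v'$ does not. The machine gives the same final answer on both, so $z$ spoils $v$ or $v'$, a contradiction. ∎

In terms of compression, Lemma 4.2 says that we can describe a handled sequence by a state and an index of $(w^2-w)B$ bits. This saves at least $wB/2$ bits, which is possible for only a few sequences.

**Corollary 4.3.** *If $S\le wB/2$ then, at any position, at most $1/16$ of all sequences $x$ are handled by some state.*

*Proof.* There are $q^{w^2}$ sequences and at most $q^{w/2}$ states. By Lemma 4.2 the fraction is at most $q^{-w/2}$, and $q\ge4$ and $w\ge4$. ∎

One probe now gives a bound in terms of the error probability at each position.

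**Theorem 4.4.** *Let $m$ be sufficiently large and let $2^{-\sqrt m}\le\delta\le1/\log^4m$. Any streaming pattern matching algorithm that errs at each position with probability at most $\delta$ uses $\Omega(\sqrt{\log m}\,\log(1/\delta))$ bits, even on binary texts of length $2m$.*

*Proof.* Let
$$w=\left\lfloor\sqrt{(\log m)/2}\right\rfloor,\qquad B=\left\lfloor\tfrac14\log(1/\delta)\right\rfloor .$$
For large $m$ we have $w\ge4$ and $B\ge2$. Also $2^{w^2}\le\sqrt m$ and $B\le\sqrt m$, so our construction applies. Since $q^2\le\delta^{-1/2}$ and $\delta^{-1/2}\ge\log^2m$,
$$\varepsilon\ \ge\ \frac{\sqrt\delta}{2w^3}\ \ge\ \delta\cdot\frac{\log^2m}{2w^3}\ \ge\ 2\delta$$
for large $m$.

Assume $S\le wB/2$. Choose $x$ uniformly, let the pattern be $p(x)$, and let the text be a random probe for $x$ followed by enough 0s to make its length $2m$.

Fix the algorithm's random choices. By Corollary 4.3, with probability at least $15/16$ the state in which it starts the text does not handle $x$. Its answer at the end of the probe is thus wrong with probability at least $15\varepsilon/16>\delta$.

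This remains true when we average over the random choices. Hence there are a fixed pattern, text and position for which the error probability exceeds $\delta$, a contradiction. We conclude that $S>wB/2$. ∎

With $\delta=1/n$, Theorem 4.4 already shows that the usual high-probability guarantee costs $\Omega(\log^{3/2}n)$ bits when $n=2m$. For longer texts, even a constant probability of overall success is too much to ask. Corollary 4.3 covers all states at once, so nothing the machine learns from earlier probes protects it from the next one.

**Theorem 4.5.** *Let $m$ be sufficiently large and let $m\log^4m\le n\le2^{\sqrt m}$. Any streaming pattern matching algorithm whose answers on every binary input are all correct with probability at least $1/2$ uses $\Omega(\sqrt{\log m}\,\log(n/m))$ bits.*

*Proof.* Let $w$ be as in the previous proof and let $B=\lfloor\frac14\log(n/m)\rfloor$. Again $w\ge4$, $B\ge2$ and $2^{w^2}B\le m$. Let $N=\lfloor n/(2m)\rfloor\ge n/(4m)$. Since $q^2\le\sqrt{n/m}$,
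$$\varepsilon N\ \ge\ \frac{\sqrt{n/m}}{8w^3}\ \ge\ \frac{\log^2m}{8w^3}\ \ge\ 2$$
for large $m$.

Assume $S\le wB/2$ and fix the algorithm's random choices. Choose $x$ uniformly and let the pattern be $p(x)$. The text consists of $N$ independent random probes for $x$, each followed by enough 0s to make its length $2m$, and then enough further 0s to make the total length $n$. The probes thus start at fixed positions.

Call one of these $N$ positions *hard* for $x$ if no state handles $x$ there. By Corollary 4.3, the expected number of positions that are not hard is at most $N/16$. By Markov's inequality, with probability at least $7/8$ at least $N/2$ positions are hard.

Fix such an $x$. At a hard position, whatever the earlier probes were, the machine is in a state that does not handle $x$. Conditioned on those probes, it errs at the end of the next one with probability greater than $\varepsilon$. Over the choice of both $x$ and the probes, therefore, all its answers are correct with probability at most
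$$\frac18+(1-\varepsilon)^{N/2}\ \le\ \frac18+\frac1e\ <\ \frac12 .$$
The same bound holds when we average over the random choices, so it holds for some fixed input, a contradiction. We conclude that $S>wB/2$. ∎

**Corollary 4.6.** *For any constant $c>1$ and $n=\lceil m^c\rceil$, reporting exactly the occurrences with probability at least $1/2$ takes $\Omega(\log^{3/2}n)$ bits. In particular, we cannot do it with a constant number of $O(\log n)$-bit words.*

## 5 Conclusions and Future Work

We have shown that streaming pattern matching needs asymptotically more memory than testing equality. The main idea was to run a finite-state machine on patterns with nested incompressible periods, and to show by substitution that few such patterns can be served by any of its states. We have also shown that, when each answer need only be correct with constant probability, the complexity is $(\log m)^{1+o(1)}$. There the main idea was to let the pattern's own prefix decide where the text is cut, so that no level of the recursion has to remember a position.

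Neither pair of bounds is tight, and we leave the remaining gaps as questions.

**Open Problem 5.1.** *When $n=m^2$ and all the answers must be correct with constant probability, where between $\log^{3/2}n$ and $\log^2n$ bits does the complexity lie?*

**Open Problem 5.2.** *When each answer must be correct with constant probability, are $O(\log m)$ bits enough?*
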